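\documentclass[a4paper,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KC}{K^{\mathbb{C}}}
\DeclareMathOperator{\curl}{curl}

\title{Determining a perfectly conducting obstacle\\ by a single far-field measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
At any wavenumber, and for almost every orientation of an incident electromagnetic plane wave, one far-field pattern distinguishes a given perfectly conducting Lipschitz obstacle from all other Lipschitz obstacles. For a body of revolution every direction of incidence other than the axis will do, with a proviso for one linear polarization.
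\end{abstract}

\section{Introduction}

Let $D\subset\R^3$ be a perfect conductor. We take $D$ to be the closure of a nonempty bounded open set with Lipschitz boundary, and we require $G=\R^3\setminus D$ to be connected. Such a set will be called an \emph{obstacle}.

Given a wavenumber $k>0$, a direction $\omega\in\mathbb{S}^2$ and a polarization $p\in\C^3\setminus\{0\}$ with $p\cdot\omega=0$, the total electric field $E$ solves
\begin{equation}\label{dirpbm}
\left\{\begin{array}{ll}
\curl\curl E-k^2E=0 & \text{in }G,\\
E(x)=p\,\rme^{\rmi k\omega\cdot x}+E^s(x) & x\in G,\\
\nu\times E=0 & \text{on }\partial G,\\
\curl E^s\times x-\rmi k|x|E^s\to0 & \text{as }|x|\to\infty.
\end{array}\right.
\end{equation}
What one measures is the \emph{far-field pattern} $E_\infty$, the tangential field on $\mathbb{S}^2$ defined by
\begin{equation}\label{asympt}
E^s(x)=\frac{\rme^{\rmi k|x|}}{|x|}\left\{E_\infty(\hat x)+O(|x|^{-1})\right\},\qquad \hat x=x/|x|.
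\end{equation}
Whether one such pattern determines $D$ is the electromagnetic form of Schiffer's problem. We show that it does, for every obstacle and every wavenumber, when the wave $(\omega,p)$ is replaced by $(R\omega,Rp)$ and the rotation $R$ avoids a set of measure zero (Theorem~\ref{mainthm}). Nothing needs to be known about the size, the shape or the number of components of the obstacle. If $D$ is a body of revolution, then no direction is exceptional, apart possibly from the axis (Theorem~\ref{revthm}); the competing obstacle need not be symmetric. We make no claim about the exceptional rotations or about axial incidence.

For sound-soft acoustic obstacles, Schiffer's eigenvalue argument gives uniqueness from infinitely many waves, and D.~Colton and B.~Sleeman \cite{CS} reduced this number to one for small obstacles. One wave also suffices within the class of polyhedra, by the theorem of G.~Alessandrini and L.~Rondi \cite{AR}, which followed work of J.~Cheng and M.~Yamamoto \cite{CY}, and within the class of nowhere analytic obstacles \cite{HNS}.

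For the Maxwell system, the classical uniqueness theorem uses all directions and polarizations, see \cite[Chapter~7]{CK}, where balls are also treated. Polyhedra were handled, through a reflection principle, by H.~Liu, M.~Yamamoto and J.~Zou \cite{LYZ} and by H.~Liu \cite{Liu08}; see \cite{LRX} for stability. Unconditional uniqueness is announced in the preprint \cite{GLiu}. We do not use it, and the later literature continues to treat the single measurement problem as unsolved, even in acoustics \cite{Liu24,LLO}.

Closer to our statement is the observation of H.~Liu \cite{Liu24} that two \emph{given} sound-soft obstacles are almost surely distinguished by a random plane wave. There the exceptional set depends on both obstacles. Since $D$ has uncountably many competitors, a result of that kind does not provide any wave which determines $D$. Our exceptional set does not depend on the competitor.

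We take from \cite{AR} the plan of studying the surfaces, away from the obstacle, on which the field happens to satisfy the boundary condition, and of following them to infinity. The surfaces are now curved, so we cannot reflect across them. We follow them instead in the complex domain, letting the rotation become complex too. The main tool, Theorem~\ref{surfthm}, says in essence that such a surface cannot move with the incident wave unless it is a plane of symmetry of the field.

Section~\ref{thmsec} contains the statements, and derives the uniqueness theorems from Theorem~\ref{surfthm}. The latter is proved in Section~\ref{pathsec}. There a maximum principle finds a complex point where the incident wave dominates (Lemma~\ref{maxlem}), and a path from that point to infinity shows that the surface is flat (Lemmas~\ref{flatlem} and~\ref{pathlem}).

\section{The uniqueness results}\label{thmsec}

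The dot product on $\C^3$ is bilinear, and $|\cdot|$ is the Hermitian norm. We say that a field is \emph{normal} at a point of a surface if $\nu\times E=0$ there. The boundary condition in \eqref{dirpbm} means that
\begin{equation}\label{weak}
\curl(1_GE)=1_G\curl E\quad\text{in }\mathcal{D}'(\R^3),
\end{equation}
with $1_GE$ and $1_G\curl E$ locally square integrable. The direct problem is well posed, for any entire solution as incident field \cite{KH}. Moreover, the nontangential maximal function of $E$ belongs to $L^2(\partial G)$, and the nontangential limit of $E$ exists and is normal almost everywhere \cite{MMP}.

We say that $D$ is \emph{determined by the wave} $(\omega,p)$ if no other obstacle has the same far-field pattern for this wave.

\begin{teo}\label{mainthm}
Let $D$ be an obstacle and let $k$, $\omega$, $p$ be fixed. Then $D$ is determined by the wave $(R\omega,Rp)$ for almost every $R\in SO(3)$. More precisely, the exceptional rotations form a pluripolar subset of $SO(3,\C)$.
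\end{teo}

\begin{teo}\label{revthm}
Let the obstacle $D$ be invariant under the rotations about an axis of direction $a$. Let $k>0$ and let $\omega$ not be parallel to $a$. If $p\cdot a\neq0$, then $D$ is determined by the wave $(\omega,p)$. If $p\cdot a=0$, then no other obstacle with $C^1$ boundary has the same far-field pattern.
\end{teo}

Recall that a set is pluripolar if it is locally contained in the $-\infty$ set of a plurisubharmonic function, not identically $-\infty$; see \cite{Kl}.

From now on $\omega=e_1$ and $|p|=1$. We call $p$ \emph{linear} if $p\times\bar p=0$, and in that case we may assume $p=e_3$. We treat two situations together:
\begin{enumerate}[(A)]
\item $K=SO(3)$;
\item $K$ is the group of rotations about an axis through the origin, whose unit direction $a$ is not parallel to $e_1$, and $D$ is $K$-invariant. In this case we set $X(x)=a\times x$.
\end{enumerate}
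Let $\KC\subset SO(3,\C)$ be the complexification of $K$. Real analytic submanifolds of $K$ of positive codimension, zero sets of nontrivial real analytic functions, and countable unions of pluripolar sets are pluripolar in $\KC$. Pluripolar subsets of $K$ have Haar measure zero.

For $R\in K$, let $E(\cdot,R)$ be the total field of $D$ for the wave $(Re_1,Rp)$. An \emph{exterior domain} is a connected open set $W$ with bounded complement. We say that $E(\cdot,R)$ \emph{extends} to $W$ if it agrees near infinity with a real analytic field in $W$, for which we keep the same symbol.

\begin{defin}
A \emph{conducting surface} for a field is a connected real analytic surface on which the field is normal. If $p$ is linear, a \emph{mirror} for $R$ is a plane orthogonal to $Rp$ on which $E(\cdot,R)$ is normal outside a bounded set. If $p$ is not linear there are no mirrors.

We say that $R\in K$ is \emph{regular} if, whenever $E(\cdot,R)$ extends to an exterior domain $W$,
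\begin{enumerate}[(i)]
\item $E(\cdot,R')$ extends to $W$ for every $R'\in K$;
\item each conducting surface for $E(\cdot,R)$ in $W$ either lies in a mirror for $R$ or is conducting for all the fields $E(\cdot,R')$, $R'\in K$.
\end{enumerate}
\end{defin}

\begin{teo}\label{surfthm}
All $R\in K$ outside a pluripolar set are regular.
\end{teo}

The proof occupies Section~\ref{pathsec}. Here we deduce Theorems~\ref{mainthm} and~\ref{revthm}, after some lemmas which do not depend on Theorem~\ref{surfthm}.

\begin{lem}\label{basiclem}
Let $E=E(\cdot,R)$. Then $E\times\bar E\not\equiv0$. There is at most one mirror for $R$, and if $\sigma$ is the reflection in it, then $\sigma D$ and $D$ have the same far-field pattern for $R$.
\end{lem}

\begin{proof}
We may take $R=I$. If $p$ is not linear, $E\times\bar E\to p\times\bar p\neq0$ at infinity. If $p=e_3$, then by \eqref{asympt}
\[
E\times\bar E=-\frac{2\rmi}{|x|}\,\Im\left(\rme^{\rmi k|x|(1-\hat x_1)}\,p\times E_\infty(\hat x)\right)+O(|x|^{-2}).
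\]
If this vanishes identically, then $p\times E_\infty=0$, and $E_\infty=0$ because it is tangential. By Rellich's lemma $E^s=0$, so $\nu$ is parallel to $e_3$ almost everywhere on $\partial D$. The divergence theorem for $x_1e_1$ then gives $D$ zero volume, which is absurd.

Let $\sigma_0$ be the linear part of $\sigma$. The total field of $\sigma D$ is $-\sigma_0E(\sigma x)$. On the far part of the mirror, this field and its curl have the same tangential components as $E$ and $\curl E$. By Holmgren's theorem the two fields agree near infinity; this is the reflection principle of \cite{LYZ}. Two mirrors would be parallel and would make $E^s$ periodic near infinity, hence zero, which has just been excluded.
\end{proof}

Let $W$ be an exterior domain and $D'$ an obstacle with exterior $G'$. Let $\widetilde W$ be the unbounded component of $W\cap G'$ and set
\[
S(W,D')=\partial\widetilde W\cap W.
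\]
Near each point of this set $\widetilde W$ coincides with $G'$, since $G'$ is locally a connected epigraph. Thus $S(W,D')$ is relatively open in $\partial D'$. It is nonempty if $D'$ meets $W$. If $D'$ and $D$ have the same pattern for $R$ and $E(\cdot,R)$ extends to $W$, then by Rellich's lemma $E(\cdot,R)$ equals the total field of $D'$ in $\widetilde W$. Hence it is normal almost everywhere on $S(W,D')$.

\begin{lem}\label{alllem}
Let $R$ be regular, let $E(\cdot,R)$ extend to $W$, and let $D'$ and $D$ have the same pattern for $R$. Then every $E(\cdot,R')$, $R'\in K$, is normal almost everywhere on the part of $S(W,D')$ outside the mirror for $R$.
\end{lem}

\begin{proof}
On a Lipschitz graph $x_3=f(x')$, a field $E$ is normal exactly where
\begin{equation}\label{normal}
E_j(x',f(x'))+E_3(x',f(x'))\,\partial_jf(x')=0,\qquad j=1,2.
\end{equation}
Take $E=E(\cdot,R)$ and a local graph representation of $S(W,D')$. By \eqref{normal} and continuity, $|E|\le C|E_3|$ on the graph. Where $E\neq0$, therefore, $\nabla f$ is an analytic function of $(x',f)$, and $f$ is analytic by the theory of ordinary differential equations. The zero set of $E$ is a countable union of analytic submanifolds of dimension at most two, and those of dimension two are conducting. So, up to a set of zero area, $S(W,D')$ is covered by countably many conducting surfaces, and it has the same tangent plane as these at almost every common point. Now apply (ii).
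\end{proof}

\begin{lem}\label{gluelem}
Let $E$ be a total field of $D$. Let $V\subset G$ be open and, near each point of $\partial V\cap G$, a Lipschitz epigraph. If $E$ is normal almost everywhere on $\partial V\cap G$, then $\curl(1_VE)=1_V\curl E$ in $\mathcal{D}'(\R^3)$.
\end{lem}

\begin{proof}
The identity holds off $\partial G$ by Stokes' theorem. Near a point of $\partial G$ write $G=\{x_3>f(x')\}$ and let $\chi_\epsilon=\min\{1,((x_3-f)/\epsilon-1)_+\}$. Then
\[
\curl(\chi_\epsilon1_VE)=\chi_\epsilon1_V\curl E+1_V\nabla\chi_\epsilon\times E.
\]
The local $L^1$ norm of the last term is at most the average, over $\epsilon<h<2\epsilon$, of $\int|(-\nabla f,1)\times E(x',f+h)|\,dx'$. This tends to zero by dominated convergence.
\end{proof}

\begin{lem}\label{tanglem}
In case \textnormal{(B)}, let all the fields $E(\cdot,R)$ extend to $W$ and be normal almost everywhere on a measurable subset $S\subset W$ of a Lipschitz surface. Then $\nu\cdot X=0$ almost everywhere on $S$.
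\end{lem}

\begin{proof}
We may assume that $S$ is relatively compact in $W$. Let $R_\phi\in K$ be the rotation by the angle $\phi$. The identity $E(x,R_\phi)=R_\phi E(R_{-\phi}x,I)$ holds near infinity and, by analytic continuation, near $S$ for small $\phi$. By continuity in $\phi$, at almost every $x\in S$ all the fields are normal. For these $x$ and small $\phi$, the point $R_{-\phi}x$ is a zero of $E(\cdot,I)\times\overline{E(\cdot,I)}$. Such zeros form a set of volume zero, by Lemma~\ref{basiclem}. The map $(x,\phi)\mapsto R_{-\phi}x$ has Jacobian $|\nu\cdot X|$, so the area formula gives the result.
\end{proof}

\begin{lem}\label{incllem}
Let $D'$ be an obstacle. If every $E(\cdot,R)$, $R\in K$, is normal almost everywhere on $S=S(G,D')$, then $D'\subset D$. In particular this holds if $D'$ and $D$ have the same pattern for every $R\in K$.
\end{lem}

\begin{proof}
Suppose that $D'$ meets $G$, so that $S$ has positive area.

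In case (A) there are $x_0\in S$ and a real tangent vector $\tau\ne0$ with $\tau\cdot E(x_0,R)=0$ for all $R$. Let $(\mathcal{E},\mathcal{H})$ be the total field produced, in the presence of $D$, by an electric dipole $\tau$ at $x_0$. By mixed reciprocity \cite{Po}, which is Green's formula for $E$ and $\mathcal{E}$, the number $\tau\cdot E(x_0,R)$ is a fixed nonzero multiple of $Rp\cdot\mathcal{E}_\infty(-Re_1)$. So the latter vanishes for all $R$. Taking linear combinations over the rotations about $e_1$, we may replace $p$ by a nonzero $q$ with $e_1\times q=\pm\rmi q$. A vector orthogonal to $e_1$ and to $q$ is a multiple of $q$. Hence $\mathcal{H}_\infty=\hat x\times\mathcal{E}_\infty=\mp\rmi\mathcal{E}_\infty$, and by Rellich's lemma $\mathcal{H}=\mp\rmi\mathcal{E}$ in $G\setminus\{x_0\}$. This is impossible, since at $x_0$ the field $\mathcal{E}$ has a pole of order three and $\mathcal{H}$ one of order two.

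In case (B) we adapt Schiffer's argument. Let $\widetilde G$ be the unbounded component of $G\cap G'$, and let $V$ be the complement in $G$ of its closure. Then $V$ is open, bounded and nonempty, and $\partial V\cap G=S$. By Lemma~\ref{tanglem}, $X\cdot\nabla1_V=0$ in $G$, so $V$ is $K$-invariant up to a null set. For $n\in\mathbb{Z}$ put
\[
E^n=\int_0^{2\pi}\rme^{-\rmi n\phi}E(\cdot,R_\phi)\,d\phi,\qquad F=1_VE^n.
\]
By Lemma~\ref{gluelem}, $\curl F=1_V\curl E^n$ in $\R^3$. Since $F$ vanishes in $D$, it belongs to $H_0(\curl,G)$. Testing the equation for $E^n$ with $\bar F$ gives $\|\curl F\|=k\|F\|$, in $L^2$ norms. Differentiating $R_\phi F(R_{-\phi}x)=\rme^{\rmi n\phi}F(x)$, we find
\[
\rmi nF=a\times F-(X\cdot\nabla)F=X\times\curl F-\nabla(X\cdot F).
\]
Thus $X\cdot F\in H^1(\R^3)$, and it vanishes outside $V$. So it belongs to $H^1_0(G)$, and its gradient is orthogonal to the divergence free field $E^n$, hence to $F$. It follows that $|n|\,\|F\|^2\le k\sup_V|X|\,\|F\|^2$. For large $|n|$ we obtain $E^n=0$ in $V$, and therefore in $G$. Then the fields $E(\cdot,R_\phi)$ span a space of finite dimension. But they are linearly independent, because a nontrivial combination of plane waves with distinct directions does not tend to zero at infinity.
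\end{proof}

\begin{lem}\label{symlem}
A mirror for a regular $R$ is a plane of symmetry of $D$.
\end{lem}

\begin{proof}
The set $S(G,\sigma D)$ is contained in $\sigma D\setminus D$, so it does not meet the mirror. Lemmas~\ref{basiclem}, \ref{alllem} and~\ref{incllem} give $\sigma D\subset D$, hence $\sigma D=D$.
\end{proof}

If $D$ is not a ball, its symmetry group is either finite or has the rotations about one axis as identity component. In the second case each plane of symmetry contains the axis or is orthogonal to it.

\begin{proof}[Proof of Theorem~\ref{revthm}]
We are in case (B). If $D$ is a ball and $p$ is linear, we choose the axis parallel to $p$. By symmetry the set of regular elements is invariant under $K$, and by Theorem~\ref{surfthm} it is not empty. So every $R\in K$ is regular. Let $\Pi$ be the mirror for $I$, or the empty set if there is none.

Let $D'$ have the same pattern as $D$ for $I$. We claim that
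\begin{equation}\label{tangent}
\nu\cdot X=0\quad\text{almost everywhere on }\partial D'\setminus\Pi.
\end{equation}
For each $R\in K$ the field $E(\cdot,R)$ extends to $RG'$, and by (i) so do all the others. By Lemmas~\ref{alllem} and~\ref{tanglem}, $\nu\cdot X=0$ almost everywhere on $S(RG',D')\setminus\Pi$. Let $x\in\partial D'$ be a point of differentiability with $\nu\cdot X\ne0$. Then $R_{-\phi}x\in G'$ for all small $\phi$ of one sign. Join $x$ to infinity by a path in $G'$ which begins with a vertical segment in a Lipschitz chart. For those $\phi$, if small enough, the image of this path under $R_{-\phi}$ is still in $G'$. Hence $x\in S(R_\phi G',D')$ for some rational $\phi$. This proves \eqref{tangent}.

Suppose $\Pi\neq\emptyset$. By Lemma~\ref{symlem}, either $\Pi$ is orthogonal to the axis, or it contains the axis and $p\cdot a=0$. In the first case $\nu\cdot X=0$ almost everywhere on $\partial D'\cap\Pi$ as well. In the second case $\partial D'$ is $C^1$ by hypothesis. The part of $\partial D'$ where $\nu\cdot X\neq0$ is then a bounded open subset of $\Pi$, on which $|\nu\cdot X|=|X|$. By continuity its boundary in $\Pi$ lies on the axis, so it is empty.

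In all cases $X\cdot\nabla1_{D'}=0$, that is, $D'$ is $K$-invariant. Then $D$ and $D'$ have the same pattern for every $R\in K$, and Lemma~\ref{incllem}, applied to each of them, gives $D=D'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
A ball is determined by every wave, by Theorem~\ref{revthm} with a suitable axis. So let $D$ not be a ball, and let $K=SO(3)$. By Theorem~\ref{surfthm}, Lemma~\ref{symlem} and the remark after it, all rotations outside a pluripolar set are regular and have no mirror. Let $\mathcal{R}$ be the set of those rotations of this kind for which some obstacle $D_R\ne D$, with exterior $G_R$, has the same pattern as $D$. Suppose that $\mathcal{R}$ is not pluripolar. We shall merge many of the $D_R$ into one competitor.

By Lemmas~\ref{alllem} and~\ref{incllem}, $D_R\subset D$. For each $R\in\mathcal{R}$ choose the following data.
\begin{enumerate}[1)]
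\item An exterior domain $O\subset G_R$ which meets $D$ and is the union of finitely many balls and the exterior of a ball.
\item An integer $L$ and finitely many cylinders $Q=\{|x'|<\alpha,\ |x_3|<\beta\}$, each in its own frame, such that the closed concentric cylinders of half the size cover $\partial D_R$, and $D_R\cap Q=\{x_3\le f_R(x')\}$ with $|f_R|\le\beta/2$ and $|\nabla f_R|\le L$.
\end{enumerate}
A Lipschitz graph remains one in nearby frames, so these data can be taken from a countable collection. Passing to a subset of $\mathcal{R}$ which is not pluripolar, we may assume that they do not depend on $R$.

Let $M$ be the closure of $\bigcup_{R\in\mathcal{R}}D_R$. Each point of $\partial M$ is a limit of points of the sets $\partial D_R$, so the cylinders cover $\partial M$. In each of them $M$ is the subgraph of the Lipschitz function $f=\sup_Rf_R$. Hence the unbounded component $G^\sharp$ of $\R^3\setminus M$ is the exterior of an obstacle $D^\sharp$. Since $O\subset G^\sharp$, we have $D\not\subset D^\sharp$.

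Fix $R\in\mathcal{R}$. The extension of $E(\cdot,R)$ to $G_R$ is the total field of $D_R$, and by (i) all the other fields extend to $G_R$. Consider a cylinder which meets $\partial G^\sharp$; there $G^\sharp=\{x_3>f\}$. For $R'\in\mathcal{R}$, the set $\{x_3>\max(f_R,f_{R'})\}$ is connected and meets $G^\sharp$. So the graph of $f_{R'}$ over $\{f_{R'}>f_R\}$ belongs to $S(G_R,D_{R'})$. By Lemma~\ref{alllem}, applied to $R'$, the field $E(\cdot,R)$ is normal almost everywhere on it. Therefore every function $h=\max(f_R,f_{R_1},\dots,f_{R_n})$ satisfies \eqref{normal}, with $E=E(\cdot,R)$, almost everywhere on $\{h>f_R\}$. A sequence of such functions converges uniformly to $f$, and their gradients converge weakly. Since \eqref{normal} is linear in the gradient, $f$ satisfies it almost everywhere on $\{f>f_R\}$.

Thus $E(\cdot,R)$ is normal almost everywhere on $\partial G^\sharp\cap G_R$. By Lemma~\ref{gluelem}, applied to $D_R$, it satisfies \eqref{weak} for $G^\sharp$, so it is the total field of $D^\sharp$. Hence $D^\sharp$ and $D$ have the same pattern for every $R\in\mathcal{R}$ and, by analyticity in $R$, for every $R\in SO(3)$. Lemma~\ref{incllem} gives $D\subset D^\sharp$, a contradiction.
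\end{proof}

\section{The complex path and the proof of Theorem~\ref{surfthm}}\label{pathsec}

We first continue the fields to complex points near infinity. For the elementary properties of complex analytic sets we refer to \cite{Ch}. Let $\varrho\ge1$ be such that $D\subset\{|x|<\varrho\}$ and set
\[
\Omega=\{(z,r)\in\C^3\times\C:\ r^2=z\cdot z,\ |r|^2>4\varrho^2(1+|z|)\}.
\]
This is a double cover of an open subset of $\C^3$, on which $|z|\ge|r|\ge1$. We denote its points simply by $z$.

For $g\in\KC$, the field $gp\,\rme^{\rmi kge_1\cdot x}$ is an entire solution. Its scattered field $E^s(\cdot,g)$ depends holomorphically on $g$, and its Cauchy data on $|y|=\varrho$ are bounded by $\rme^{C\|g\|}$. Represent the components of $E^s$ by Green's formula on this sphere, with kernel $\rme^{\rmi k\rho}/4\pi\rho$, $\rho=|x-y|$. On $\Omega$ the function $\rho$ continues as
\[
\rho=r\sqrt{1+(y\cdot y-2z\cdot y)/r^2},\qquad |\rho|\ge|r|/2,\quad|\rho-r|\le C|z|/|r|.
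\]
So $E$ continues holomorphically to $\Omega\times\KC$. We also need the continuation of $\bar E$, namely $E^*(z,g)=\overline{E(\bar z,\bar g)}$. Put
\[
\xi=ge_1,\qquad s=\xi\cdot z,\qquad\delta=r-s.
\]
Then $E=\rme^{\rmi ks}(gp+\epsilon)$ and $E^*=\rme^{-\rmi ks}(g\bar p+\epsilon^*)$, where
\begin{equation}\label{est}
\rme^{k\Im\delta}|\epsilon|+\rme^{-k\Im\delta}|\epsilon^*|\le|r|^{-1}\,\rme^{C(\|g\|+|z|/|r|)}.
\end{equation}
The opposite signs are the useful feature: when one error is amplified, the other is damped.

A \emph{leaf} for $g$ is an irreducible closed analytic surface $S\subset\Omega$ along whose regular part the forms $E(\cdot,g)\cdot dz$ and $E^*(\cdot,g)\cdot dz$ vanish. On a leaf $E\times E^*=0$. A local holomorphic vector field annihilated by one of the two forms is tangent to $S$, so its integral curves through points of $S$ stay in $S$.

When $p=e_3$, let $\mathcal{B}$ be the set of $(g,c)\in\KC\times\C$ such that
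\[
gp\times E(g(w_1,w_2,c),g)=0\quad\text{for all large }(w_1,w_2)\in\R^2,
\]
where $\Re r>0$. By analyticity in $(w_1,w_2)$, the meaning of ``large'' can be fixed locally uniformly in $(g,c)$. Hence $\mathcal{B}$ is an analytic set. For real $R$ and $c$, $(R,c)\in\mathcal{B}$ means that $\{Rp\cdot x=c\}$ is a mirror. We call a leaf \emph{flat} if $p=e_3$ and the leaf lies in a plane $\{gp\cdot z=c\}$ with $(g,c)\in\mathcal{B}$.

\begin{lem}\label{flatlem}
For every $A\ge1$ there exists $T$ with the following property. If $\|g\|\le A$, any leaf $S$ for $g$ which contains a point with $|z|<A|r|$ and $|r|>T$ is flat.
\end{lem}

\begin{proof}
We use the coordinates $w=g^{-1}z$ and the fields $g^{-1}E$, $g^{-1}E^*$, still denoted by $E$, $E^*$. Thus $s=w_1$. Let $(w^0,r_0)$ be the given point. Let $d$ be $e_1$ or $e_2$, and let $n$ be a unit vector with $n\cdot d=0$.

Write $(w^0+td)\cdot(w^0+td)=(t-t_+)(t-t_-)$, so that $t_+t_-=r_0^2$. Choose a ray from the origin of the $t$-plane making an angle at least $\pi/2$ with both $t_\pm$. On this ray, and for $|t|\ge T'$ with $T'$ large, we have $|r|\ge(|t|+|r_0|)/2$ at $w^0+td$. Consider the points
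\[
w=w^0+td+vn,\qquad|v|\le\kappa(|t|+|r_0|).
\]
If $\kappa=\kappa(A)$ is small and $T$ is large, they lie in $\Omega$ and satisfy $|r|\ge(|t|+|r_0|)/4$ and $|w|\le C|r|$. At these points the right-hand side of \eqref{est} is at most $C/|r|$, with $C$ depending on $A$.

We shall solve holomorphic differential equations for $v(t)$, with $v(0)=0$, which keep $w$ in $S$ and give $|v'|\le C/|r|$. This bound implies $|v|\le C\log(2+|t|/|r_0|)$ along the ray, and also after at most two turns on a circle $|t|=\mathrm{const}\ge T'$. So, for large $T$, the solution continues along all these paths, and
\begin{equation}\label{rinf}
r=\pm(t+d\cdot w^0)+o(1)\quad\text{as }|t|\to\infty.
\end{equation}

Suppose that $p$ is not linear. At the points considered, $|\Im\delta|\le1$ implies $E\times E^*=p\times\bar p+O(1/T)\neq0$, so no such point is in $S$. Assume $\Im\delta>1$ at $w^0$; in the other case use $E^*$ and exchange $p$ and $\bar p$. Take $d=e_1$, $n=\bar p$ and $v'=-E\cdot d/E\cdot n$. By continuity $\Im\delta>1$ along the solution, so the bound on $v'$ persists. But by \eqref{rinf} either $\delta=o(1)$ or $\delta=-2t+O(1)$. In neither case can $\Im\delta>1$ hold along a full large circle.

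Hence $p=e_3$. Take $d=e_2$ and $n=e_3$. For $j=1,2$ let $q_j=E_j/E_3$ where $\Im\delta>-1$, and $q_j=E_j^*/E_3^*$ where $\Im\delta<1$. On $S$ the two definitions agree, and \eqref{est} gives
\[
|q_j|\le C|r|^{-1}\rme^{-k|\Im\delta|}.
\]
Solve $v'=-q_2$. By \eqref{rinf}, $\delta=\pm t+O(1)$. Along the solution, $q_1$ and $q_2$ are therefore holomorphic in the half-plane $\Re t>T'$ and are $O(\rme^{-k|\Im t|})$ there. By Carlson's theorem (the logarithmic integral of a nontrivial bounded holomorphic function in a half-plane converges), they vanish identically. Continuing back along the path, $q_1=q_2=0$ at $w^0$.

The same holds at the points of $S$ near $w^0$. So $dw_3=0$ on an open piece of $S$, and $S$ is a component of $\Omega\cap\{w_3=c\}$ for some $c$. It contains the points $w^0+te_2$, with $\Re r>0$, for all large real $t$ of one sign. These are connected, within $\Omega\cap\{w_3=c\}$, to the points occurring in the definition of $\mathcal{B}$. Hence $(g,c)\in\mathcal{B}$.
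\end{proof}

In Lemma~\ref{flatlem} the point must be very far compared with $\|g\|$. We next replace this requirement by one that a maximum principle can provide. Fix $T_0$ so large that the convex tube
\[
\mathcal{T}=\{z\in\C^3:\ \Re z_1>T_0,\ |z_2|<1,\ |z_3|<1\},
\]
with the branch $r=z_1+O(1/|z_1|)$, is contained in $\Omega$. Let $R\in K$, and let $R_\phi$ be the rotations in $K$ about an axis parallel neither to $e_1$ nor to $Re_1$. We call
\[
g_\phi=R_\phi R,\qquad\phi\in\Gamma=\C/2\pi\mathbb{Z},
\]
a \emph{circle through} $R$. Along it put $m=\xi_1-1$. Then $m=\alpha+\beta\cos(\phi-\phi_0)$ with $\beta>0$, so $\|g_\phi\|$, $|\xi|$ and $1+|m|$ are all comparable to $\rme^{|\Im\phi|}$. In the next two lemmas a circle is fixed, and constants may depend on it.

\begin{lem}\label{pathlem}
If $T$ is large enough, any leaf for $g_\phi$ which contains a point $z\in\mathcal{T}$ with
\begin{equation}\label{good}
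\Re z_1>T,\qquad\text{and either }\ |m|<1\ \text{ or }\ |\Im(z_1m)|>|z_1m|/2,
\end{equation}
is flat.
\end{lem}

\begin{proof}
If $|m|<1$, then $g_\phi$ is bounded and Lemma~\ref{flatlem} applies. Let $|m|\ge1$. Call the point $z^0$, mark the values at it by the index $0$, and put $\ell=|r_0|$, $b=|\xi|\ge1$. Since $\delta_0=-z^0_1m+O(b)$, for large $T$ we have
\[
c\ell b\le|\delta_0|\le C\ell b,\qquad|\Im\delta_0|\ge|\delta_0|/3.
\]
We assume $\Im\delta_0>0$; otherwise we use $E^*$ and exchange $p$ and $\bar p$.

Choose $\theta=\rme^{\pm\rmi\pi/6}$ so that $\theta\delta_0$ makes an angle at least $\pi/6$ with $-r_0$. For $\tau\ge0$ let
\[
\lambda=\sqrt{1+\theta\tau},\qquad z(\tau)=z^0+\eta\,\xi,\qquad
\eta=-r_0\frac{\lambda-1}{\lambda}-\delta_0\frac{(\lambda-1)^2}{2\lambda}.
\]
Along this path $s=s_0+\eta$ and $r^2-s^2$ is constant. One checks that
\[
\delta=\delta_0\lambda,\qquad r=\frac{2r_0+\theta\delta_0\tau}{2\lambda},\qquad\frac{d\eta}{d\lambda}=-\frac r\lambda.
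\]
Since $|\arg\lambda|\le\pi/12<\arcsin(1/3)$, we have $\Im\delta\ge c\ell b\sqrt{1+\tau}$. By the choice of $\theta$, $|r|$ is comparable to $\ell(1+b\tau)/\sqrt{1+\tau}$. It follows that $|d\eta/d\tau|\le C\ell b$ and $|\eta|\le C|r|\tau/(1+\tau)$. Therefore
\[
\frac{|z|}{|r|}\le C\Big(1+\frac{b\tau}{1+\tau}\Big)\le C\min\{b,\,|r|/\ell\}.
\]
So, for large $T$, the unit ball about $z(\tau)$ lies in $\Omega$, and $r$ and $s$ vary in it by $O(b)$. On this ball \eqref{est} gives
\[
|\epsilon|\le\exp\big(Cb-c\ell b\sqrt{1+\tau}\big).
\]

Let $n=g_\phi\bar p$, so that $|n|\le Cb$. The curve $z(\tau)+v(\tau)n$ stays in the leaf if
\[
v(0)=0,\qquad\frac{dv}{d\tau}=-\frac{\epsilon\cdot\xi}{1+\epsilon\cdot n}\,\frac{d\eta}{d\tau}.
\]
As long as $|vn|\le1$, we have
\[
|vn|\le C\ell b^3\int_0^\infty\exp\big(Cb-c\ell b\sqrt{1+\tau}\big)\,d\tau.
\]
This is less than $1/2$ for large $T$, uniformly in $b\ge1$. Thus the curve is defined for all $\tau\ge0$. On it $|z|\le Cb|r|$ and $|r|\to\infty$, while $g_\phi$ is fixed. Lemma~\ref{flatlem} now applies.
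\end{proof}

By a \emph{hypersurface} we mean a nonempty closed complex analytic subset of pure codimension one. A hypersurface in $P\times\Gamma$ is \emph{vertical} if it has the form $Z'\times\Gamma$.

\begin{lem}\label{maxlem}
Let $P\subset\C^3$ be open and convex, and let $Z\subset P\times\Gamma$ be a hypersurface which is not vertical. Then its projection is dense in $P$. If $P=\mathcal{T}$, then for every $T\geq T_0$ some point $(z,\phi)\in Z$ satisfies \eqref{good}.
\end{lem}

\begin{proof}
Suppose that the fibres $Z_z$, lifted to $\C$, are empty for all $z$ in an open set. Fix $\phi_1\in\C$. The set $P'=\{z\in P:\phi_1\notin Z_z\}$ is the complement of a proper analytic subset, so it is connected. The complement of a hypersurface in $P\times\C$ is pseudoconvex. By Hartogs' theorem, $-\log\operatorname{dist}(\phi_1,Z_z)$ is therefore plurisubharmonic on $P'$ or identically $-\infty$. It is $-\infty$ on an open set, hence everywhere. So each fibre is empty or all of $\C$, and $Z$ is vertical. This proves the first statement.

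Let $P=\mathcal{T}$ and suppose that no point of $Z$ satisfies \eqref{good}. Then on $Z\cap\{\Re z_1>T\}$ we have
\[
|m|\ge1,\qquad\Re\big((z_1m)^2\big)\ge|z_1m|^2/2.
\]
By density there are $(z^0,\phi^0)\in Z$ and $T_1$ with $T<T_1<\Re z_1^0$. Let $Y$ be the set of $(z_1,\phi)$ with $\Re z_1>T$ and $(z_1,z_2^0,z_3^0,\phi)\in Z$. It is locally the zero set of one holomorphic function, so it has no isolated points. Let
\[
h=A(z_1-T_1)-(z_1m)^2,
\]
with $A>0$ so large that $\Re h(z_1^0,\phi^0)>0$. On $Y\cap\{\Re z_1\ge T_1\}$, the function $\Re h$ tends to $-\infty$ at infinity, and it is negative where $\Re z_1=T_1$. So it attains its maximum on a nonempty compact subset of $\{\Re z_1>T_1\}$. By the maximum principle this subset is open in $Y$. It is thus a compact analytic subset of $\C\times\Gamma\simeq\C\times\C^*$, hence finite. Its points are then isolated in $Y$, a contradiction.
\end{proof}

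We now bring this information back from infinity. A \emph{chain} is a finite sequence $P_0,\dots,P_n$ of polydiscs in $\C^3$, each with a real rational centre and equal rational radii, such that $P_0\subset\mathcal{T}$ and $P_{j-1}\cap P_j\ne\emptyset$. There are countably many chains. A chain is \emph{admissible} if $E$ continues holomorphically from $\mathcal{T}\times\KC$ along $P_0\times\KC,\dots,P_n\times\KC$. Then $E^*$ continues as well.

\begin{prop}\label{moveprop}
Let $E$ be continued along an admissible chain, and let $g_\phi$ be a circle through $R$. Let $F(x,\phi)$ be real valued and analytic near $(x_0,0)$, where $x_0\in P_n\cap\R^3$, with $F(x_0,0)=0$ and $\nabla_xF\ne0$. Suppose that $E(\cdot,g_\phi)$ is normal on $\Sigma_\phi=\{F(\cdot,\phi)=0\}$ for all small real $\phi$. Then, near $x_0$, either $\Sigma_\phi$ does not depend on $\phi$, or $\Sigma_0$ lies in a mirror for $R$.
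\end{prop}

\begin{proof}
Complexify $F$. On the germ $\{F=0\}$ we have
\begin{equation}\label{tang}
\nabla_zF\times E=\nabla_zF\times E^*=0.
\end{equation}
By Lemma~\ref{basiclem} and analytic continuation, $\{E\times E^*=0\}$ is a proper analytic subset of each $P_j\times\Gamma$. So the germ lies in an irreducible component $Z_n$ of this set which is a hypersurface of $P_n\times\Gamma$. If $Z_n$ is vertical, the first alternative holds.

Otherwise, by Lemma~\ref{maxlem}, $Z_n$ meets $P_{n-1}\times\Gamma$, and so shares an open piece with an irreducible hypersurface $Z_{n-1}\subset\{E\times E^*=0\}$ there. Proceeding in this way, we obtain $Z_n,\dots,Z_0$ and finally an irreducible hypersurface $Z\subset\Omega\times\Gamma$, each sharing an open piece with the next. Their regular parts are connected. Hence \eqref{tang}, $\nabla_zF\not\equiv0$ and $\partial_\phi F\not\equiv0$, written for any local defining function $F$, pass from each to the next. In particular none of them is vertical, which justifies the repeated use of Lemma~\ref{maxlem}.

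By the second part of that lemma, $Z$ has a nonempty open set of regular points $(z,\phi)$ with $z\in\mathcal{T}$ at which \eqref{good} holds and $\nabla_zF\neq0$. At such a point the irreducible component through $z$ of $\{z':(z',\phi)\in Z\}$ is a leaf for $g_\phi$. It is flat by Lemma~\ref{pathlem}. Hence $p=e_3$ and, on an open piece of $Z$,
\[
\nabla_zF\times g_\phi p=0,\qquad(g_\phi,\,g_\phi p\cdot z)\in\mathcal{B}.
\]
Both conditions are analytic, so they pass from $Z$ to $Z_0,\dots,Z_n$. At $\phi=0$ they give the second alternative.
\end{proof}

The last ingredient is a known fact about separately holomorphic functions, going back to Hartogs, Lelong and Siciak; see \cite{JP}. We include the short proof.

\begin{lem}\label{hartogslem}
If $E(\cdot,R)$ continues along a chain for all $R$ in a set $\mathcal{R}\subset K$ which is not pluripolar, then the chain is admissible.
\end{lem}

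\begin{proof}
A plurisubharmonic function on $\KC$ which is bounded above is constant. Indeed it is constant on each entire curve $\phi\mapsto R_\phi R$, whatever the axis. These curves join any two points of $K$, and by the polar decomposition they cover $\KC$.

Let $P(z_0,\alpha)\subset P(z_0,\beta)$ be concentric polydiscs of radii $\alpha<\beta$. Let $U$ be holomorphic on $P(z_0,\alpha)\times\KC$, and let $U(\cdot,R)$ extend to $P(z_0,\beta)$ for $R\in\mathcal{R}$. With $c_\mu(g)$ the Taylor coefficients at $z_0$, put
\[
v_j=j^{-1}\log\max_{|\mu|=j}|c_\mu|,\qquad v=\limsup_jv_j.
\]
The $v_j$ are plurisubharmonic and locally uniformly bounded above. Moreover $v\le-\log\alpha$ on $\KC$ and $v\le-\log\beta$ on $\mathcal{R}$. The upper regularization of $v$ is therefore a constant, possibly $-\infty$. By the Bedford--Taylor theorem it equals $v$ outside a pluripolar set \cite{Kl}, so it is at most $-\log\beta$. By Hartogs' lemma, the Taylor series converges locally uniformly on $P(z_0,\beta)\times\KC$.

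To pass from $P_{j-1}$ to $P_j$, apply this finitely many times, moving $z_0$ along the segment from a point of $P_{j-1}\cap P_j$ to the centre of $P_j$. The function obtained agrees with the previous one on the overlap for $R\in\mathcal{R}$, hence for all $g\in\KC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surfthm}]
Let $d=\dim K$. We remove from $K$ countably many pluripolar sets, as follows.
\begin{enumerate}[1)]
\item For each chain which is not admissible, we remove the $R$ such that $E(\cdot,R)$ continues along it. They form a pluripolar set by Lemma~\ref{hartogslem}.
\item For each pair of admissible chains which end with the same polydisc and give different continuations of $E$, we remove the $R$ for which the two continuations of $E(\cdot,R)$ coincide. They lie in a proper analytic subset.
\item For each admissible chain, consider the set $\{E\times\bar E=0\}$ in $(P_n\cap\R^3)\times K$. By Lemma~\ref{basiclem} it is a real analytic set of dimension at most $d+2$. Write it as a countable union of connected analytic submanifolds, on each of which the projection to $K$ has constant rank. We remove the projections of those of rank less than $d$. Those of rank $d$ and dimension $d+2$ are covered by countably many analytic families of discs $\Sigma_R$, with $R$ in a connected open subset of $K$. In each family, $E(\cdot,R)$ is normal on $\Sigma_R$ either for all $R$, or only for $R$ in a proper analytic subset. In the latter case we remove that subset.
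\end{enumerate}

Let $R$ be a remaining rotation, and let $E(\cdot,R)$ extend to an exterior domain $W$. Consider the polydiscs $P$, of the kind used in chains, such that $P\cap\R^3\subset W$ and this extension continues holomorphically to $P$. They cover $W$. Since $W$ is connected, each of them is the end of a chain of such polydiscs, starting from a fixed distant $P_0\subset\mathcal{T}$. By 1), all these chains are admissible. By 2), the continuation of $E$ to $P\times\KC$ does not depend on the chain. The continuations therefore agree on overlaps, and they define extensions of all the fields $E(\cdot,R')$ to $W$, analytic in $R'$. This proves (i).

Let $\Sigma\subset W$ be a conducting surface for $E(\cdot,R)$ which does not lie in a mirror. By analyticity no open piece of it does. Choose one of the above chains whose last polydisc meets $\Sigma$. On $\Sigma$ we have $E\times\bar E=0$. The submanifolds in 3) of dimension less than $d+2$ have fibres over $R$ which are empty or of dimension at most one. So $\Sigma$ meets one of the discs $\Sigma_R$ in a set of positive area, and hence shares an open piece with it. By 3), the whole family of discs consists of conducting surfaces.

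Apply Proposition~\ref{moveprop} to this family, along any circle $g_\phi$ through $R$. The second alternative is excluded, so an open piece of $\Sigma$ is conducting for $E(\cdot,g_\phi)$ for small $\phi$. By analyticity, all of $\Sigma$ is conducting for $E(\cdot,g_\phi)$ for all real $\phi$. The real points of the circles through $R$ form a dense subset of $K$, and (ii) follows by continuity.
\end{proof}

\end{document}
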